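# Hopf invariants and signature formulas for real map germs

Claude

*Autonomous unpublished manuscript*

**Abstract.** To a real analytic map germ $f:(\mathbb R^{2m},0)\to(\mathbb R^{m+1},0)$ with an isolated zero, where $m$ is even, we attach an explicit finite-dimensional algebra carrying a quadratic form. We show that the signature of this form is twice the Hopf invariant of $f$. This extends the Eisenbud–Levine–Khimshiashvili formula for the local degree to the only other homotopy groups of spheres that are infinite.

As a consequence we obtain an algebraic formula for the enhanced Milnor number of an isolated critical point of a map $\mathbb R^4\to\mathbb R^2$, a calculation that Rudolph asked for in 1987. We also obtain an inequality of Petrovsky–Oleinik type for the Hopf invariant of a homogeneous polynomial map.

## 1. Introduction

A map germ $f:(\mathbb R^n,0)\to(\mathbb R^p,0)$ with an isolated zero sends a small sphere about the origin into $\mathbb R^p\setminus 0$, and so determines an element of $\pi_{n-1}(S^{p-1})$. When $n=p$ this element is the ***local degree***. In 1977 David Eisenbud and Harold Levine [EL], and independently Giorgi Khimshiashvili [Khi], expressed it as the signature of a quadratic form on the local algebra of $f$.

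By a theorem of Serre [Ser], the group $\pi_{n-1}(S^{p-1})$ is infinite in just one other case, namely $n=2m$ and $p=m+1$ with $m$ even. There the homotopy class is determined modulo torsion by the ***Hopf invariant*** $H(f)$. For germs $\mathbb R^4\to\mathbb R^3$ it is determined by $H(f)$ completely. The 1977 formula does not apply, since the local algebra of $f$ is now infinite-dimensional.

Our first main result, Theorem A, associates to $f$ a germ $\Phi_f$ from $\mathbb R^{2m+1}$ to itself and asserts that

$$2H(f)=\deg_0\Phi_f .$$

This leads to a signature formula valid for every analytic germ with an isolated zero. Our second, Theorem B, uses the formula to bound the Hopf invariant of a homogeneous map in terms of its degree.

We first define $\Phi_f$, then state the two theorems, and finally describe the question about fibered links that they address.

### The chord map of a germ

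Let $m\ge2$ be even, and let $f=(f_1,\dots,f_{m+1})$ be a real analytic germ on $(\mathbb R^{2m},0)$ with $f(0)=0$. Put $v=(0,\dots,0,1)\in\mathbb R^{2m}$. Separating even and odd powers of $t$, write

$$f_i(x+tv)=P_i(x,t^2)+t\,Q_i(x,t^2).$$

This defines analytic germs $P_i(x,u)$ and $Q_i(x,u)$ on $\mathbb R^{2m}\times\mathbb R$, which are polynomials if $f_i$ is. Set $R=P_{m+1}^2-u\,Q_{m+1}^2$, so that

$$R(x,t^2)=f_{m+1}(x+tv)\,f_{m+1}(x-tv).$$

The ***chord map*** of $f$ is the germ at $0\in\mathbb R^{2m+1}$ given by

$$\Phi_f=(P_1,\dots,P_m,\ Q_1,\dots,Q_m,\ R),$$

and the ***chord algebra*** of $f$ is

$$\mathcal A_f=\mathbb R\{x_1,\dots,x_{2m},u\}\big/(P_1,\dots,P_m,Q_1,\dots,Q_m,R).$$

For $u\neq0$, the first $2m$ components of $\Phi_f$ vanish exactly when both ends of the chord $x\pm\sqrt u\,v$ lie on $\{f_1=\dots=f_m=0\}$. The ends are real when $u>0$ and complex conjugate when $u<0$.

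Suppose that $\mathcal A_f$ is finite-dimensional and nonzero. Choose a linear functional $\varphi$ on it that is positive on the Jacobian determinant of $\Phi_f$. The ***chord signature*** $\sigma(f)$ is the signature of the bilinear form $(a,b)\mapsto\varphi(ab)$. If $\mathcal A_f=0$ we set $\sigma(f)=0$.

For degenerate germs $\mathcal A_f$ can be infinite-dimensional, and a fixed correction term repairs this. For $N\ge 2$ let

$$g^{[N]}=\big(x_1^N+x_{m+1}^{N-1}x_{2m},\ \dots,\ x_m^N+x_{2m}^{N-1}x_{2m},\ \ x_{2m}^N\big),$$

where the $i$-th component is $x_i^N+x_{m+i}^{N-1}x_{2m}$ for $i\le m$. Let $f^{[N]}$ be the sum of $g^{[N]}$ and the Taylor polynomial of $f$ of degree $N-1$.

### Statement of results

An analytic germ with an isolated zero satisfies a Łojasiewicz inequality $|f(x)|\ge c|x|^{\ell}$ near the origin, for some $c>0$ and $\ell\geq1$.

**Theorem A.** *Let $f:(\mathbb R^{2m},0)\to(\mathbb R^{m+1},0)$ be a real analytic germ with an isolated zero, where $m$ is even. Then*

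$$H(f)=\tfrac12\deg_0\Phi_f \tag{1}$$

*whenever $\Phi_f$ has no zeros in a punctured neighborhood of the origin, and*

$$H(f)=\tfrac12\,\sigma(f) \tag{2}$$

*whenever $\mathcal A_f$ is finite-dimensional. In all cases, for every integer $N>\ell$ the chord algebra of $f^{[N]}$ is finite-dimensional and*

$$H(f)=\tfrac12\,\sigma\big(f^{[N]}\big). \tag{3}$$

*If $f$ is a polynomial map of degree at most $d$, one may take $N=(2d)^{2m}$.*

**Conventions.** Euclidean spaces are oriented by the order of their coordinates, with $u$ last, and spheres are oriented as boundaries of balls. The complex Hopf map $S^3\to S^2$ has Hopf invariant $+1$. If $\Phi_f(0)\ne0$, then $\deg_0\Phi_f=0$.

Formula (3) involves no general position hypothesis and no generic choices. The algebra depends on the coordinates, but the theorem shows that its signature depends only on the homotopy class of $f$.

Now let $F=(F_1,F_2):(\mathbb R^4,0)\to(\mathbb R^2,0)$ be an analytic germ with an isolated critical point. Regard the gradients $A=\nabla F_1$ and $B=\nabla F_2$ as quaternions, and put

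$$l_F=\operatorname{Im}(B\bar A),\qquad r_F=\operatorname{Im}(\bar AB).$$

These are germs $\mathbb R^4\to\mathbb R^3$. Rudolph [R1] attached to $F$ two integers $\lambda(F)$ and $\rho(F)$. For polynomial $F$ they are invariants of the fibered link of $F$, and their sum is its Milnor number. The integer $\lambda$ is called the ***enhanced Milnor number***.

**Corollary.** *For all sufficiently large $N$,*

$$\lambda(F)=-\tfrac12\,\sigma\big(l_F^{[N]}\big)\qquad\text{and}\qquad\rho(F)=\tfrac12\,\sigma\big(r_F^{[N]}\big).$$

*If $F$ is a polynomial map of degree at most $D$, one may take $N=(4D-4)^4$.*

For the second theorem, let $\Pi_m(d)$ be the central coefficient of the polynomial

$$(1+s+\dots+s^{d-1})^m\,(1+s+\dots+s^{d-2})^m\,(1+s^2+\dots+s^{2d-2}).$$

This polynomial has degree $\nu=m(2d-3)+2d-2$, which is even.

**Theorem B.** *Let $m$ be even, and let $f:\mathbb R^{2m}\to\mathbb R^{m+1}$ be a homogeneous polynomial map of degree $d\geq2$ vanishing only at the origin. Then*

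$$|H(f)|\le\tfrac12\,\Pi_m(d).$$

*For fixed $m$ and even $d\to\infty$, both this bound and the largest value of $|H(f)|$ have order $d^{2m}$.*

The Borsuk–Ulam theorem rules out odd $d$. For maps $\mathbb R^4\to\mathbb R^3$ of degrees $2$, $4$ and $6$ the bounds are $1$, $35$ and $214$. The first of these is attained. We do not know the exact maximum in general, and we make no claim about the torsion part of the homotopy class when $m>2$.

The idea behind Theorem A is that $H(f)$ counts chords of a fixed small length, parallel to $v$, that join the preimages of the two poles of $S^m$. These are the real chords with both ends on $\{f_1=\dots=f_m=0\}$ at which $R$ is negative. On a pair of conjugate points, $R$ is a squared absolute value and is never negative. So the degree of $\Phi_f$, computed over the negative end of the last axis, sees the chords we want and no others.

Section 2 recalls the Hopf invariant and expresses it as a count of chords. Section 3 recalls the signature formula for the degree and shows that the correction term does its job. Theorem A and its corollary are proved in Section 4. Theorem B is proved in Section 5, which ends with a computation by hand.

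### Background and Motivation

**Fibered links.** A polynomial map $\mathbb R^4\to\mathbb R^2$ with an isolated critical point determines a fibered link in $S^3$ [Mil]. Rudolph defined $\lambda$ and $\rho$ as Hopf invariants, and interpreted each as the intersection number of two semialgebraic surfaces. He pointed out that it seems hard to express these numbers inside real algebraic geometry, because the algebraic sets containing the surfaces carry no natural integral orientation. He asked for integer intersection numbers, "calculable inside real semi-algebraic geometry", that would give the topological answers [R1, Remarks 3.10(3)].

The corollary supplies this calculation for $\lambda$ and $\rho$. Rudolph later studied $\lambda$ through Whitehead's integral [R2], and Inaba [Ina] computed it for a class of mixed polynomials. We know of no earlier algebraic formula for general $F$.

**Petrovsky–Oleinik inequalities.** Arnol'd [Arn] used the signature formula to bound the degree of a homogeneous map by the dimension of the middle graded piece of its local algebra. Khovanskii [Kho] showed that this bound is sharp. Theorem B comes from applying Arnol'd's argument to the chord algebra.

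**Other formulas.** The use of an extra component to encode a sign condition in a local degree goes back to formulas for counting branches of real curves; see Szafraniec [Sz]. The closest precedents for Theorem A are the signature formulas of Karolkiewicz, Nowel and Szafraniec [KNS] for the intersection number of a polynomial immersion, and of Krzyżanowska and Szafraniec [KS] for maps into Stiefel manifolds. Both concern primary invariants, which can be read from homology. The Hopf invariant is a secondary one.

Treating real chords and chords with conjugate ends together is an idea from Viro's encomplexed writhe [Vir]. The Hopf invariant of a particular map can also be found algorithmically after triangulating, for instance as in [MS]. Our concern is with a closed formula in the coefficients of $f$.

## 2. The Hopf invariant

### Definition and properties

Let $f$ be smooth on the ball $|x|\le2\varepsilon$ in $\mathbb R^{2m}$ and vanish only at the origin, and write $\hat f=f/|f|$. Let $\omega$ be an $m$-form on $S^m$ with integral $1$. The punctured ball has the homotopy type of $S^{2m-1}$, and $0<m<2m-1$. Hence $\hat f^*\omega=d\alpha$ on the punctured ball, for some $(m-1)$-form $\alpha$. Whitehead's formula [Wh] reads

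$$H(f)=\int_{|x|=\varepsilon}\alpha\wedge\hat f^*\omega .$$

The value does not change if the second factor is replaced by $\hat f^*\omega'$, where $\omega'$ is any other $m$-form with integral $1$. Indeed $\omega'=\omega+d\zeta$, and by Stokes' theorem the two integrals differ by $\pm\int\hat f^*(\omega\wedge\zeta)$. This is zero, since $\omega\wedge\zeta$ has degree greater than $m$.

We use three standard facts [BT, §17]:

- $H$ is a homotopy invariant.
- Precomposing with a map of degree $k$ multiplies $H$ by $k$, and postcomposing multiplies it by $k^2$.
- For every even $m$, some map $S^{2m-1}\to S^m$ has Hopf invariant $2$.

### Counting chords

Let $\gamma$ be a smooth map between oriented manifolds of equal dimension, and let $K$ be a compact, relatively open subset of a fiber $\gamma^{-1}(q)$. We write $\deg(\gamma;K)$ for the local degree along $K$. This is the signed number of preimages near $K$ of a regular value close to $q$. It is additive in $K$.

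Let $p_\pm=(0,\dots,0,\pm1)$ be the poles of $S^m$, and let $D$ be the closed ball $|x|\le\varepsilon$. For $|s|<\varepsilon$ define

$$\gamma_s:D\setminus\{\pm sv\}\longrightarrow S^m\times S^m,\qquad \gamma_s(x)=\big(\hat f(x+sv),\ \hat f(x-sv)\big).$$

The next proposition is a form of Hopf's description of $H$ as a linking number. We include a proof because the zero of $f$ needs attention.

**Proposition 2.1.** *Let $0<|\tau|<\varepsilon$, and suppose that*

*(a) $\gamma_s(x)\ne(p_+,p_-)$ whenever $|x|=\varepsilon$ and $|s|\le|\tau|$;*

*(b) $\hat f(2\tau v)\ne p_+$ and $\hat f(-2\tau v)\ne p_-$.*

*Then $K=\gamma_\tau^{-1}(p_+,p_-)$ is a compact subset of the interior of $D\setminus\{\pm\tau v\}$, and $\deg(\gamma_\tau;K)=H(f)$.*

*Proof.* By (a), (b) and compactness, we can choose small disjoint closed balls $B_\pm$ about $\pm\tau v$ in the interior of $D$, and small closed caps $V_\pm$ about $p_\pm$, with the following properties:

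- $\hat f(x+\tau v)\notin V_+$ for $x\in B_+$;
- $\hat f(x-\tau v)\notin V_-$ for $x\in B_-$;
- $\gamma_s(x)\notin V_+\times V_-$ for $|x|=\varepsilon$ and $|s|\le|\tau|$.

Let $W$ be $D$ with the interiors of $B_\pm$ removed. Then $K$ lies in the interior of $W$, and $\gamma_\tau(\partial W)$ misses $V_+\times V_-$. So if $\omega_\pm$ are $m$-forms with integral $1$ supported in $V_\pm$, we have

$$\deg(\gamma_\tau;K)=\int_W\gamma_\tau^*(\omega_+\times\omega_-).$$

Write $\hat f^*\omega_+=d\alpha$ and $\hat f^*\omega_-=\eta$. Let $T_s$ be translation by $sv$, and put

$$\theta_s=T_s^*\alpha\wedge T_{-s}^*\eta .$$

The integrand above is $d\theta_\tau$. We evaluate the integral of $\theta_\tau$ on each of the three boundary spheres of $W$.

On $\partial B_-$ the form $T_{-\tau}^*\eta$ vanishes, so there is no contribution.

On the whole ball $B_+$ the form $T_\tau^*\alpha$ is smooth and closed. It has degree $m-1\ge1$, and is therefore exact. Since $\eta$ is closed, $\theta_\tau$ is exact on $\partial B_+$, and again there is no contribution.

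Finally, consider the product of $\partial D$ with the interval from $0$ to $\tau$. Pull back $\alpha$ by $(x,s)\mapsto x+sv$ and $\eta$ by $(x,s)\mapsto x-sv$, and take the wedge product. The differential of the resulting form is the pullback of $\omega_+\times\omega_-$ by $(x,s)\mapsto\gamma_s(x)$, which is zero. Hence

$$\int_{\partial D}\theta_\tau=\int_{\partial D}\theta_0=\int_{\partial D}\alpha\wedge\hat f^*\omega_-=H(f).$$

The proposition now follows from Stokes' theorem on $W$. ∎

## 3. The chord algebra

### The signature formula for the degree

We use the following theorem of Eisenbud and Levine [EL] and Khimshiashvili [Khi]; see [Eis] for an exposition.

**Signature Theorem.** *Let $\Phi:(\mathbb R^k,0)\to(\mathbb R^k,0)$ be an analytic germ whose local algebra $\mathcal A$ is finite-dimensional. Then the origin is an isolated zero of $\Phi$, and the Jacobian determinant $J$ of $\Phi$ is nonzero in $\mathcal A$. For every linear functional $\varphi$ on $\mathcal A$ with $\varphi(J)>0$, the form $(a,b)\mapsto\varphi(ab)$ is nondegenerate and has signature $\deg_0\Phi$.*

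In particular, $\sigma(f)$ is well defined and equal to $\deg_0\Phi_f$ whenever $\mathcal A_f$ is finite-dimensional.

### The correction term

Give each $x_i$ weight $1$ and $u$ weight $2$. If $f$ is homogeneous of degree $N$, then $P_i$, $Q_i$ and $R$ are weighted homogeneous of weights $N$, $N-1$ and $2N$.

**Lemma 3.1.** *For $N\ge2$, the only complex zero of the chord map of $g=g^{[N]}$ is the origin.*

*Proof.* Let $(x,u)$ be a complex zero, and write $y=x_{2m}$. Here $R=(y^2-u)^N$, so $u=y^2$.

For $i<m$ we have

$$Q_i=x_{m+i}^{N-1},\qquad P_i=x_i^N+x_{m+i}^{N-1}\,y,$$

so $x_{m+i}=x_i=0$.

The $m$-th component of $g$ is $x_m^N+y^N$. It vanishes at both points $x\pm yv$, because its values there are $P_m\pm yQ_m$. These two equations read $x_m^N+(2y)^N=0$ and $x_m^N=0$. Thus $x_m=y=u=0$. ∎

**Proposition 3.2.** *Let $h$ be any polynomial map $\mathbb R^{2m}\to\mathbb R^{m+1}$ of degree less than $N$. Then the chord map of $h+g^{[N]}$ has only finitely many complex zeros. In particular, its local algebra at the origin is finite-dimensional.*

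*Proof.* Call this chord map $\Psi$. The terms of highest weight in its components are the components of the chord map of $g^{[N]}$.

Suppose that $\Psi$ had an unbounded sequence of complex zeros. Write them as $(r_jx^{(j)},r_j^2u^{(j)})$, where $r_j\to\infty$ and $|x^{(j)}|+|u^{(j)}|^{1/2}=1$. Divide each equation by $r_j$ raised to its top weight, and pass to a convergent subsequence. The limit is a zero of the chord map of $g^{[N]}$ other than the origin, contrary to Lemma 3.1.

The zero set of $\Psi$ is therefore a bounded complex algebraic set, and so is finite. The last assertion follows from the Nullstellensatz. ∎

## 4. Proof of Theorem A

### Proof of Theorem A, formula (1)

Write $f'=(f_1,\dots,f_m)$, $P=(P_1,\dots,P_m)$ and $Q=(Q_1,\dots,Q_m)$. Choose $\varepsilon>0$ so small that:

- $f$ is defined on the ball $|x|\le2\varepsilon$ and vanishes there only at the origin;
- $\Phi_f$ is defined on $\{|x|\le\varepsilon,\ |u|\le\varepsilon^2\}$ and has no zero there except possibly the origin.

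Let $\Lambda=\{0\}\times(-\infty,0]\subset\mathbb R^{2m+1}$ be the closed negative half of the last axis.

When $u=0$ we have $P=f'(x)$ and $R=f_{m+1}(x)^2$. So $\Phi_f(x,0)\in\Lambda$ forces $f(x)=0$. By compactness there is a $\tau$ with $0<\tau<\varepsilon$ such that

$$\Phi_f(x,u)\notin\Lambda\qquad\text{for }|x|=\varepsilon,\ |u|\le\tau^2. \tag{4}$$

**Reduction to chords of one length.** The degree $\deg_0\Phi_f$ is the degree of $\Phi_f/|\Phi_f|$ on the boundary of the cylinder

$$C=\{|x|\le\varepsilon,\ |u|\le\tau^2\}.$$

We compute it over the south pole of $S^{2m}$.

By (4), the south pole has no preimages on the side of $C$. It has none on the bottom either, because there

$$R=P_{m+1}^2+\tau^2Q_{m+1}^2\ge0 .$$

So its preimage is $K\times\{\tau^2\}$, where $K$ is the compact subset of the interior of $D$ defined by

$$f'(x+\tau v)=f'(x-\tau v)=0,\qquad f_{m+1}(x+\tau v)\,f_{m+1}(x-\tau v)<0.$$

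Projection to the first $2m$ coordinates treats the orientation of the top of $C$ as it treats that of the northern hemisphere of $S^{2m}$. It treats the southern hemisphere in the opposite way. Therefore

$$\deg_0\Phi_f=-\deg\big((P,Q)(\,\cdot\,,\tau^2);\,K\big).$$

For $s=\pm\tau$, put $G_s(x)=\big(f'(x+sv),\,f'(x-sv)\big)$. At $u=\tau^2$ we have

$$P=\frac{f'(x+\tau v)+f'(x-\tau v)}2,\qquad Q=\frac{f'(x+\tau v)-f'(x-\tau v)}{2\tau}.$$

Thus $(P,Q)$ is obtained from $G_\tau$ by a linear map of determinant $(-1/2\tau)^m$. This is positive, since $m$ is even. Hence

$$\deg_0\Phi_f=-\deg(G_\tau;K). \tag{5}$$

**Checking the hypotheses of Proposition 2.1.** We claim that the proposition applies to both $\tau$ and $-\tau$.

Suppose that $\gamma_s(x)=(p_+,p_-)$ with $|x|=\varepsilon$ and $|s|\le\tau$. Then $s\ne0$, because the poles are distinct. It follows that $P=Q=0$ and $R<0$ at $(x,s^2)$, contrary to (4). This proves (a).

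Suppose next that $f'(2sv)=0$ for $s=\tau$ or $s=-\tau$. The chord with midpoint $x=sv$ has ends $0$ and $2sv$. The map $f'$ vanishes at both ends, and $f_{m+1}$ vanishes at the first. So $\Phi_f(sv,\tau^2)=0$, contrary to the choice of $\varepsilon$. Thus neither of $\hat f(\pm2\tau v)$ is a pole, which proves (b).

**The count.** The set $K$ is the disjoint union of the two compact sets

$$K_s=\gamma_s^{-1}(p_+,p_-),\qquad s=\pm\tau,$$

and Proposition 2.1 gives $\deg(\gamma_s;K_s)=H(f)$ for each.

Use projection to the first $m$ coordinates as a chart on each open hemisphere of $S^m$. Exactly one of these two charts reverses orientation. In these charts, $\gamma_s$ agrees near $K_s$ with $G_s$, up to multiplying each block of $m$ components by a positive function. Consequently

$$\deg(G_s;K_s)=-H(f).$$

The maps $G_\tau$ and $G_{-\tau}$ differ by an exchange of the two blocks, which preserves orientation because $m$ is even. So

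$$\deg(G_\tau;K)=\deg(G_\tau;K_\tau)+\deg(G_{-\tau};K_{-\tau})=-2H(f).$$

Together with (5), this proves formula (1). ∎

### Proof of Theorem A, formulas (2) and (3)

Formula (2) follows from formula (1) and the Signature Theorem.

For formula (3), note that $f^{[N]}-f=O(|x|^N)$. Since $N>\ell$, we have $|f^{[N]}-f|<|f|$ on a small punctured ball. Hence $f^{[N]}$ has an isolated zero, and the straight-line homotopy shows that $H(f^{[N]})=H(f)$. The chord algebra of $f^{[N]}$ is finite-dimensional by Proposition 3.2, so formula (2) applies to $f^{[N]}$.

For the explicit value of $N$ we use a theorem of Gwoździewicz [Gw]. It says that a real polynomial of degree $e$ in $n$ variables with an isolated zero at the origin is at least $c|x|^{(e-1)^n+1}$ in absolute value near the origin. Applied to $|f|^2$, it allows us to take

$$\ell=\tfrac12\big((2d-1)^{2m}+1\big)<(2d)^{2m}.$$

This completes the proof of Theorem A. ∎

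### Proof of the corollary

We have

$$|l_F|^2=|r_F|^2=|A|^2|B|^2-\langle A,B\rangle^2,$$

so both germs vanish exactly at the critical points of $F$. By [R1, Lemma 1.2 and Definition 3.1],

$$\lambda(F)=-H(l_F)\qquad\text{and}\qquad\rho(F)=H(r_F).$$

Now apply formula (3) with $m=2$. If $F$ has degree at most $D$, then $l_F$ and $r_F$ have degree at most $2D-2$. ∎

### Families, and the factor one half

Since the correction term does not depend on $f$, formula (3) can be applied to whole families at once.

**Proposition 4.1.** *Given $m$ and $d$, there are real polynomials $q_1,\dots,q_r$ in the coefficients of $f$ such that*

$$2H(f)=\operatorname{sign}q_1(f)+\dots+\operatorname{sign}q_r(f)$$

*for every polynomial map $f$ of degree at most $d$ with an isolated zero at the origin.*

*Proof.* Parusiński and Szafraniec [PS] proved the following. If every member of a polynomial family of maps $\mathbb R^k\to\mathbb R^k$ has an isolated zero at the origin, then the local degree is a sum of signs of polynomials in the parameters.

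Apply this to the chord maps of $|x|^2f+g^{[N]}$, where $N=(2d+4)^{2m}$ and $f$ ranges over all maps of degree at most $d$. These chord maps vanish at the origin, and the zero is isolated by Proposition 3.2. When $f$ has an isolated zero, Theorem A identifies the degree with $2H(|x|^2f)=2H(f)$. ∎

The factor $\frac12$ cannot be avoided, even for quadratic maps $\mathbb R^4\to\mathbb R^3$. A symmetric matrix whose entries are rational functions of the coefficients has constant rank on a dense open set. Its signature therefore has constant parity there. But $H=1$ near the Hopf map, and $H=0$ near the map $(|x|^2,0,0)$.

## 5. Proof of Theorem B

### The upper bound

For $f$ homogeneous of degree $d$, the components of $\Phi_f(x,t^2)$ are $2m+1$ forms in the $2m+1$ variables $(x,t)$. Their resultant is a polynomial in the coefficients of $f$. By Lemma 3.1 it does not vanish at $g^{[d]}$, so it is nonzero on a dense set.

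A small perturbation of $f$ creates no new real zeros and does not change $H(f)$. We may therefore assume that the origin is the only complex zero of $\Phi_f$.

The components of $\Phi_f$ then form a regular sequence, and $\mathcal A_f$ is a graded algebra with Hilbert series

$$\frac{(1-s^d)^m\,(1-s^{d-1})^m\,(1-s^{2d})}{(1-s)^{2m}\,(1-s^2)}.$$

This is the polynomial that defines $\Pi_m(d)$. The Jacobian determinant of $\Phi_f$ has weight

$$md+m(d-1)+2d-(2m+2)=\nu .$$

Choose $\varphi$ to vanish on all graded pieces of weight other than $\nu$. The form then pairs weight $j$ only with weight $\nu-j$. The pieces with $j\ne\nu/2$ together make up a hyperbolic orthogonal summand, which has signature zero. Hence $|\sigma(f)|$ is at most the dimension of the piece of weight $\nu/2$, and formula (2) gives

$$2|H(f)|\le\Pi_m(d).$$

### The order of growth

The number $\Pi_m(d)$ counts the integer solutions of

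$$a_1+\dots+a_m+b_1+\dots+b_m+2c=\nu/2$$

with $0\le a_i\le d-1$, $0\le b_i\le d-2$ and $0\le c\le d-1$. Since $c$ is determined by the other variables, $\Pi_m(d)\le d^{2m}$.

For a lower bound, approximate a map $S^{2m-1}\to S^m$ of Hopf invariant $2$ by a polynomial map $h$, of degree $k$ say, having no zeros on the sphere. The quadratic map

$$w(x)=2x_1x-|x|^2(1,0,\dots,0)$$

satisfies $|w(x)|=|x|^2$ and has degree $2$ on $S^{2m-1}$. So

$$f_0(x)=|x|^{2k}\,h\big(w(x)/|x|^2\big)$$

is a homogeneous polynomial map of degree $2k$ that vanishes only at the origin, and $H(f_0)=4$. The same substitution lets Theorem A compute the Hopf invariant of any polynomial map $S^{2m-1}\to\mathbb R^{m+1}\setminus0$.

For odd $e$, Khovanskii [Kho] constructed a homogeneous polynomial map $\kappa:\mathbb R^{m+1}\to\mathbb R^{m+1}$ of degree $e$, vanishing only at the origin, whose local degree is the central coefficient of $(1+s+\dots+s^{e-1})^{m+1}$. That coefficient is the largest one, so it is at least $e^m/(m+1)$.

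Given a large even $d$, let $e$ be the largest odd integer with $2ke\le d$. Then $|x|^{d-2ke}\,\kappa(f_0(x))$ is a homogeneous polynomial map of degree $d$ vanishing only at the origin. Its Hopf invariant is at least $4e^{2m}/(m+1)^2$, which has order $d^{2m}$. This completes the proof of Theorem B. ∎

### Low dimensions and low degrees

For quadratic maps the Hilbert series is $(1+s)^m(1+s^2)$, and Theorem B reads

$$|H(f)|\le\binom{m}{m/2-1}.$$

Now let $m=2$ and $d=2e$. We must count the quadruples for which $S=a_1+a_2+b_1+b_2$ is even and lies between $d-2$ and $3d-4$. Half of all $d^2(d-1)^2$ quadruples have $S$ even. Those with $S$ too small are matched with those with $S$ too large by the symmetry $S\leftrightarrow4d-6-S$. Therefore

$$|H(f)|\ \le\ e^2(2e-1)^2-\sum_{i=1}^{e-1}\binom{2i+1}3\ =\ \frac{22e^4-20e^3+5e^2-e}{6}.$$

This gives the values $1$, $35$ and $214$ quoted in the introduction.

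### A sample computation

Consider the quadratic map

$$f=\big(x_1^2+x_2^2-x_3^2-x_4^2,\ \ x_2x_3-x_1x_4,\ \ x_1x_3+x_2x_4+\tfrac12x_3^2\big).$$

Put $z=x_1+ix_2$ and $w=x_3+ix_4$. Where the first two components vanish we have $z=\pm w$, and the third component is $\pm|w|^2+\frac12x_3^2$. So the last term can be shrunk to zero without creating zeros. What remains is the complex Hopf map, up to a linear change in the target. Hence $H(f)=1$.

The chord map has components

$$P_1=x_1^2+x_2^2-x_3^2-x_4^2-u,\qquad P_2=x_2x_3-x_1x_4,$$

$$Q_1=-2x_4,\qquad Q_2=-x_1,\qquad R=\big(x_1x_3+x_2x_4+\tfrac12x_3^2\big)^2-ux_2^2 .$$

Eliminating $x_1$, $x_4$ and $u$, and writing $a=x_2$ and $b=x_3$, we find

$$\mathcal A_f=\mathbb R[a,b]\big/(ab,\ b^4-4a^4).$$

This algebra has dimension $8$, and the Jacobian determinant of $\Phi_f$ equals $16a^4$ in it. The middle graded piece has basis $a^2,b^2$. Taking $\varphi(a^4)=1$, the form on this piece has matrix $\operatorname{diag}(1,4)$. So $\sigma(f)=2=2H(f)$, in agreement with Theorem A, and the bound of Theorem B is attained.

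## References

[Arn] V. I. Arnol'd, Index of a singular point of a vector field, the Petrovskii–Oleinik inequality, and mixed Hodge structures, *Funct. Anal. Appl.* 12 (1978), 1–12.

[BT] R. Bott and L. Tu, *Differential Forms in Algebraic Topology*, Springer, 1982.

[Eis] D. Eisenbud, An algebraic approach to the topological degree of a smooth map, *Bull. Amer. Math. Soc.* 84 (1978), 751–764.

[EL] D. Eisenbud and H. I. Levine, An algebraic formula for the degree of a $C^\infty$ map germ, *Ann. of Math.* 106 (1977), 19–44.

[Gw] J. Gwoździewicz, The Łojasiewicz exponent of an analytic function at an isolated zero, *Comment. Math. Helv.* 74 (1999), 364–375.

[Ina] K. Inaba, On the enhancement to the Milnor number of a class of mixed polynomials, *J. Math. Soc. Japan* 66 (2014), 25–36.

[Khi] G. N. Khimshiashvili, On the local degree of a smooth map, *Soobshch. Akad. Nauk Gruz. SSR* 85 (1977), 309–312.

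[Kho] A. G. Khovanskii, Index of a polynomial vector field, *Funct. Anal. Appl.* 13 (1979), 38–45.

[KNS] I. Karolkiewicz, A. Nowel and Z. Szafraniec, An algebraic formula for the intersection number of a polynomial immersion, arXiv:0807.1838.

[KS] I. Krzyżanowska and Z. Szafraniec, Polynomial mappings into a Stiefel manifold and immersions, arXiv:1111.4030.

[Mil] J. Milnor, *Singular Points of Complex Hypersurfaces*, Princeton University Press, 1968.

[MS] O. R. Musin and T. Shamazov, Computing the Hopf invariant, arXiv:2512.03201.

[PS] A. Parusiński and Z. Szafraniec, Algebraically constructible functions and signs of polynomials, *Manuscripta Math.* 93 (1997), 443–456.

[R1] L. Rudolph, Isolated critical points of mappings from $\mathbf R^4$ to $\mathbf R^2$ and a natural splitting of the Milnor number of a classical fibered link. Part I, *Comment. Math. Helv.* 62 (1987), 630–645.

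[R2] L. Rudolph, Whitehead's integral formula, isolated critical points, and the enhancement of the Milnor number, arXiv:0912.4974.

[Ser] J.-P. Serre, Homologie singulière des espaces fibrés, *Ann. of Math.* 54 (1951), 425–505.

[Sz] Z. Szafraniec, On the number of branches of a 1-dimensional semianalytic set, *Kodai Math. J.* 11 (1988), 78–85.

[Vir] O. Viro, Encomplexing the writhe, *Amer. Math. Soc. Transl. Ser. 2* 202 (2001), 241–256.

[Wh] J. H. C. Whitehead, An expression of Hopf's invariant as an integral, *Proc. Nat. Acad. Sci. USA* 33 (1947), 117–123.
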